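\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\M}{\mathcal{M}}
\newcommand{\vol}{\operatorname{vol}}

\title{Extendable segments and an effective Margulis lemma in manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The generalized Margulis lemma says that, in an $n$-manifold with sectional curvature at least $-1$, the short loops at a point generate a group with a nilpotent subgroup of bounded index. Its known proofs use compactness, and give no value for the index or for the length of the loops. This paper proves the lemma with index $C(n)=\exp(2000\,n^4\log^2 n)$ and length $1/C(n)$. In particular, the bound on the index for fundamental groups of non-negatively curved manifolds is effective. We reduce the problem to a stability property of midpoints of minimizing geodesics. It implies that the displacement of any isometry over a small ball is at most $(90n)^3$ times its largest displacement at $n+1$ points chosen in advance.
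\end{abstract}

\section{Introduction}

A Riemannian manifold may contain very short loops which cannot be contracted, even when its curvature is under control. Flat tori and lens spaces are the simplest examples. To describe how manifolds collapse we first need to know which groups such loops can generate. The answer is that the group is nilpotent up to finite index, and a statement of this kind is called a Margulis lemma. It involves two constants: one says how short the loops must be, and the other bounds the index. We would like both to depend only on the dimension, and we would like to know what they are.

When the curvature is bounded on both sides, the commutator of two small motions is smaller than either of them. This principle goes back to Jordan, Bieberbach and Zassenhaus. It underlies the classical Margulis lemma \cite{BGS} and Gromov's theorem on almost flat manifolds \cite{Gromov}, which Buser and Karcher \cite{BK} proved with explicit constants.

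Without an upper curvature bound this commutator estimate is no longer available. Gromov \cite{Gromov} showed that a lower bound still controls the number of generators. Fukaya and Yamaguchi \cite{FY} proved that short loops generate a virtually nilpotent group, but did not bound the index of the nilpotent subgroup. Such a bound was obtained by Kapovitch, Petrunin and Tuschmann \cite{KPT}, using gradient flows on limit spaces. Kapovitch and Wilking \cite{KW} then proved the lemma under a lower Ricci curvature bound. A different route to virtual nilpotency, through approximate groups, was found by Breuillard, Green and Tao \cite{BGT}.

These four works share a limitation. Each supposes that there is a sequence of counterexamples and passes to a limit, so it shows that the constants exist without estimating them. Whether the bound on the index can be made effective is an open problem even for non-negative sectional curvature (see \cite[Section 2]{Wilking}). We solve this problem, and we estimate the length of the loops as well. Throughout, $n\geq2$, $\log$ is the natural logarithm, and
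$$C(n)=\exp\left(2000\,n^4\log^2n\right).$$

\begin{thm*}
Let $\M$ be a complete $n$-manifold with sectional curvature at least $-1$, and let $p\in\M$. Let $\Gamma$ be a discrete group of isometries of $\M$ generated by elements which move $p$ by at most $1/C(n)$. Then $\Gamma$ has a nilpotent subgroup of index at most $C(n)$.
\end{thm*}

The action need not be free. If the curvature is non-negative then we may shrink the metric as much as we please, and the condition on the generators disappears.

\begin{thm*}
Let $\M$ be a complete $n$-manifold with non-negative sectional curvature. Then $\pi_1(\M)$ has a nilpotent subgroup of index at most $C(n)$, and so does every finite group of isometries of $\M$.
\end{thm*}

Our argument has a parallel in the stability theory for critical points of distance functions. It was developed in Euclidean space by Chazal, Cohen-Steiner and Lieutier \cite{CCL}, and extended to manifolds with curvature bounded below by Turner \cite{Turner}. Turner records the geometry at a point by a cone of directions, and obtains stability by trapping a distance between two opposing inequalities, one of them Toponogov's. We use a similar pair of inequalities at the midpoint of a minimizing geodesic, which is a critical point of the distance function from the two ends. The perturbation is an isometry. In \cite{Turner} a perturbation of size $\delta$ has an effect of order $\sqrt\delta$. We cannot afford this loss, because our isometries may be arbitrarily small. We avoid it by working in the cone of directions in which geodesics minimize on both sides of the point. There the two inequalities have the same leading term, and this term is linear in the direction. Consequently $n$ directions control all the others.

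In section two we find a point from which this cone reaches most of a small ball. In section three we prove the stability estimate and deduce that $n+1$ points control the displacement of every isometry, with a constant that does not depend on how collapsed $\M$ is. This gives a norm on $\Gamma$ which conjugation by short words distorts by a bounded factor. In section four we conclude that a shortest element has few conjugates, pass to its centralizer, and repeat.

Several of the steps adapt known ideas. Selecting shortest elements in turn is Gromov's short basis construction \cite{Gromov}. Obtaining nilpotency from a bounded action by conjugation on short elements is the strategy of \cite{FY,KPT,KW}, where the action is controlled in the limit. The four point inequalities in Lemmas \ref{lem:contract} and \ref{lem:four} are hyperbolic forms of the computation behind the shortening lemma in non-negative curvature \cite[Chapter 8]{Villani}. Contraction towards a point is used to estimate volume as in Perelman's count of extremal points (see \cite{Lebedeva}).

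\section{Cones of extendable segments}

A geodesic leaving a point of a collapsed manifold may stop minimizing almost at once, so no ball in the tangent space is a useful coordinate chart. We will instead keep only those directions in which the geodesic does minimize. In this section we show that there are many of them.

All manifolds are smooth, connected, complete and without boundary, with sectional curvature at least $-1$. We write $|xy|$ or $|x,y|$ for distance and $B(x,r)$ for a closed ball. A \emph{segment} is a unit speed minimizing geodesic. A segment $\gamma:[0,L]\to\M$ is a \emph{segment from} a closed set $K$ if $\gamma(0)\in K$ and the distance from $\gamma(L)$ to $K$ is $L$.

We use two standard forms of Toponogov's theorem \cite{BBI,CE}. If $\gamma:[s,t]\to\M$ is a segment, $\tau\in[s,t]$ and $z\in\M$, then
\begin{equation}\label{eq:side}
\cosh|z\gamma(\tau)|\geq\frac{\sinh(t-\tau)}{\sinh(t-s)}\cosh|z\gamma(s)|+\frac{\sinh(\tau-s)}{\sinh(t-s)}\cosh|z\gamma(t)|.
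\end{equation}
If two segments from $x$ to $y$ and from $x$ to $z$ meet at an angle $\phi$, then
\begin{equation}\label{eq:hinge}
\cosh|yz|\leq\cosh|xy|\cosh|xz|-\sinh|xy|\sinh|xz|\cos\phi.
\end{equation}
Put $f(t)=\cosh t-1$. Its power series shows that $f(ct)\geq c^2f(t)$ for $c\geq1$, and $f(ct)\leq c^2f(t)$ for $0\leq c\leq1$. We use this to turn estimates for $f$ into estimates for distances. Put also $\theta(D)=D/\sinh D$. This function is decreasing and $\theta(D)\geq1-D^2/6$.

\begin{lem}\label{lem:contract}
Let $\gamma_1,\gamma_2$ be segments from a closed set $K$, with lengths $L_1,L_2\leq D$, and let $\lambda\in[0,1]$. Write $o_i=\gamma_i(0)$, $m_i=\gamma_i(\lambda L_i)$ and $q_i=\gamma_i(L_i)$. Then
$$|m_1m_2|\geq\theta(D)\max\{(1-\lambda)|o_1o_2|,\ \lambda|q_1q_2|\}.$$
\end{lem}

\begin{proof}
Let $a(t)=\sinh((1-\lambda)t)/\sinh t$ and $b(t)=\sinh(\lambda t)/\sinh t$, extended continuously to $t=0$. Both are non-increasing, because $t\coth t$ is increasing. Moreover $a(D)\geq(1-\lambda)\theta(D)$ and $b(D)\geq\lambda\theta(D)$. Set $a_i=a(L_i)$, $b_i=b(L_i)$ and $\ell=|L_1-L_2|$. Applying \eqref{eq:side} along each segment gives
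$$\cosh|m_1m_2|\geq a_1a_2\cosh|o_1o_2|+a_1b_2\cosh|o_1q_2|+b_1a_2\cosh|q_1o_2|+b_1b_2\cosh|q_1q_2|.$$
For two initial pieces of one ray in the hyperbolic plane this is an equality, which reads
$$\cosh(\lambda\ell)=a_1a_2+a_1b_2\cosh L_2+b_1a_2\cosh L_1+b_1b_2\cosh\ell.$$
Since the $\gamma_i$ are segments from $K$, we have $|o_1q_2|\geq L_2$, $|q_1o_2|\geq L_1$ and $|q_1q_2|\geq\ell$. Subtracting,
$$f(|m_1m_2|)\geq f(\lambda\ell)+a_1a_2f(|o_1o_2|)+b_1b_2\big(f(|q_1q_2|)-f(\ell)\big).$$
Now $f(\lambda\ell)=b(\ell/2)^2f(\ell)\geq b(D)^2f(\ell)$. Hence $f(|m_1m_2|)\geq a(D)^2f(|o_1o_2|)+b(D)^2f(|q_1q_2|)$, and the lemma follows.
\end{proof}

For $q$ outside the cut locus of $w$, let $c_{w,\lambda}(q)$ be the point a fraction $\lambda\in(0,1]$ of the way along the segment from $w$ to $q$. The cut locus has measure zero and $c_{w,\lambda}$ is smooth on its complement. In a manifold of dimension $k$, Lemma \ref{lem:contract} with $K=\{w\}$ therefore gives
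\begin{equation}\label{eq:vol}
\vol c_{w,\lambda}(U)\geq(\theta(D)\lambda)^k\vol U\qquad\text{for measurable }U\subseteq B(w,D).
\end{equation}
In particular $\vol B(w,\lambda D)\geq(\theta(D)\lambda)^k\vol B(w,D)$.

\begin{lem}\label{lem:pack}
Let $T\geq1$ and $0<T\sigma\leq2/5$. In a manifold of dimension $k$, a ball of radius $T\sigma$ contains at most $(6T)^k$ points with mutual distances at least $\sigma$.
\end{lem}

\begin{proof}
The open balls of radius $\sigma/2$ about these points are disjoint. Their union lies within $(2T+\frac12)\sigma\leq1$ of each of the points. By \eqref{eq:vol} each ball has at least a fraction $(\theta(1)/(4T+1))^k\geq(6T)^{-k}$ of the volume of the union.
\end{proof}

From now on $\M$ has dimension $n$, the point $p\in\M$ is fixed, and
$$R=(10n)^{-7},\qquad\eta=\frac1{100n},\qquad B=B(p,R),\qquad B^+=B(p,(1+12\eta)R).$$
Define the \emph{cone of extendable directions} at $x$ to be
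$$E_x=\{v\in T_x\M:\ |v|\leq R\text{ and }t\mapsto\exp_x(tv)\text{ is minimizing on }[-1,1]\}.$$
It is compact and symmetric, and it contains a neighborhood of $0$. It need not be convex. Let $\Omega_x$ be the set of $q\in B$ for which $x$ lies on a segment from some $o\in B$ to $q$, with $|ox|=\eta|oq|$. Each point of $\Omega_x$ is reached from $x$ along a direction in $E_x$.

\begin{prop}\label{prop:generic}
There is a point $x\in B^+$ with the following property. From every $w\in B(p,3R)$ there is a segment $\gamma:[0,L]\to\M$, with $0<L\leq4R$, such that $\gamma((1-3\eta)L)$ and $\gamma((1-\eta)L)$ both lie in $\Omega_x$.
\end{prop}

\begin{proof}
Write $\theta=\theta(4R)$, so that $\theta^n>0.999$. By \eqref{eq:vol},
$$\vol B^+\leq(1+12\eta)^n\theta^{-n}\vol B\leq1.13\vol B.$$
The set $\{(x,q):q\in\Omega_x\}$ is a compact subset of $B^+\times B$. Its slice at $q\in B$ contains $c_{q,1-\eta}(B)$, which has volume at least $0.98\vol B$. By Fubini's theorem there is an $x\in B^+$ with $\vol\Omega_x\geq0.86\vol B$. Thus $\vol(B^+\setminus\Omega_x)\leq0.27\vol B$.

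Let $w\in B(p,3R)$, and let $\lambda$ be $1-\eta$ or $1-3\eta$. The map $c_{w,\lambda}$ moves points of $B$ by at most $12\eta R$, so it sends them into $B^+$. Since $(\theta\lambda)^n\geq0.96$, the points of $B$ which it sends outside $\Omega_x$ have volume less than $0.3\vol B$. Hence the set of $q\in B$ which both maps send into $\Omega_x$ has positive volume. Take $\gamma$ to be the segment from $w$ to such a point $q\neq w$.
\end{proof}

\section{Stability of midpoints}

Let $g$ be an isometry of $\M$ and let $\delta_g(x)=|x,gx|$ be its displacement function. We want to know how quickly a segment $\gamma$ can separate from its image $\tilde\gamma=g\gamma$. Write $F(t)=f(\delta_g(\gamma(t)))$. For an interval $I=[s,t]$ in the domain of $\gamma$ put
$$A=|\gamma(s)\tilde\gamma(t)|,\qquad A'=|\tilde\gamma(s)\gamma(t)|,\qquad e(I)=A+A'-2(t-s).$$
The \emph{excess} $e(I)$ is the length added by exchanging the ends of the two segments. It may be negative.

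\begin{lem}\label{lem:four}
Let $I=[s,t]$ and $\ell=t-s>0$.
\begin{enumerate}
\item[(i)] For $\tau\in I$, put $\alpha=\sinh(t-\tau)/\sinh\ell$ and $\beta=\sinh(\tau-s)/\sinh\ell$. Then
$$F(\tau)\geq\alpha^2F(s)+\beta^2F(t)+\alpha\beta(\cosh A+\cosh A'-2\cosh\ell),$$
and the expression in parentheses is at least $e(I)\sinh\ell$.
\item[(ii)] If $h>0$ and $\gamma$ is a segment on $[s,t+2h]$, then $e(I)\geq-2F(t+h)\coth h$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply \eqref{eq:side} along $\gamma$ and along $\tilde\gamma$, and subtract the identity $1=\alpha^2+\beta^2+2\alpha\beta\cosh\ell$. The last assertion follows from the convexity of $\cosh$.

For (ii), let $J=[t,t+2h]$. The path from $\gamma(s)$ to $\gamma(t+2h)$ through $\tilde\gamma(t)$ has length at least $\ell+2h$. So does the path from $\tilde\gamma(s)$ to $\tilde\gamma(t+2h)$ through $\gamma(t)$. Adding these inequalities gives $e(I)+e(J)\geq0$. Part (i) at the midpoint of $J$ gives $F(t+h)\geq\frac12e(J)\tanh h$.
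\end{proof}

A first consequence is that two interior points of a segment control the displacement at its end.

\begin{lem}\label{lem:extrapolate}
Let $0<h\leq\ell\leq1/10$ and let $\gamma:[0,\ell+2h]\to\M$ be a segment. Then
$$\delta_g(\gamma(0))\leq\frac{2\ell}h\max\{\delta_g(\gamma(\ell-h)),\ \delta_g(\gamma(\ell+h))\}.$$
\end{lem}

\begin{proof}
Use Lemma \ref{lem:four} with $I=[0,\ell]$ and $\tau=\ell-h$. Here $\alpha=\sinh h/\sinh\ell$ and $\alpha\beta\sinh\ell\leq\sinh h$, so
$$\alpha^2F(0)\leq F(\ell-h)+2F(\ell+h)\cosh h.$$
For $h\leq\ell\leq1/10$ we have $(1+2\cosh h)/\alpha^2\leq(2\ell/h)^2$.
\end{proof}

We now need to compare different segments through a point $x$. For every $z\in\M$ choose a segment from $x$ to $z$, and let $Z(z)\in T_x\M$ be the vector of length $\sinh|xz|$ in its direction, with $Z(x)=0$. No continuity in $z$ is required. The next lemma contains our two opposing inequalities. The first is the one used in \cite[Lemma 3.1]{Turner}. The second holds because $x$ is the midpoint of a segment.

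\begin{lem}\label{lem:opposing}
Let $\gamma:[-b,b]\to\M$ be a segment with $\gamma(0)=x$ and $\gamma'(0)=u$. For all $z\in\M$ and $|t|\leq b$,
$$0\leq\cosh t\cosh|xz|-\sinh t\,\langle u,Z(z)\rangle-\cosh|z\gamma(t)|\leq2\coth b\,\sinh|t|\,f(|xz|).$$
\end{lem}

\begin{proof}
Call the middle expression $\Delta(t)$. Then $\Delta(0)=0$, and $\Delta\geq0$ by \eqref{eq:hinge}. Since $|z\gamma(b)|+|z\gamma(-b)|\geq2b$, convexity gives $\cosh|z\gamma(b)|+\cosh|z\gamma(-b)|\geq2\cosh b$. Therefore
$$\Delta(b)+\Delta(-b)\leq2\cosh b\,f(|xz|).$$
A linear combination of $\cosh t$ and $\sinh t$ satisfies the interpolation formula in \eqref{eq:side} with equality. So \eqref{eq:side} implies $\Delta(\pm t)\leq\Delta(\pm b)\sinh t/\sinh b$ for $0\leq t\leq b$.
\end{proof}

\begin{prop}\label{prop:stable}
For every $x\in\M$ there are points $y_0=x,y_1,\dots,y_n$ in $B(x,3R/4)$ such that
$$\delta_g\left(\exp_x\frac v{6n}\right)\leq3\max_i\delta_g(y_i)$$
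for every isometry $g$ and every $v\in E_x$.
\end{prop}

\begin{proof}
Choose $v_1,\dots,v_n\in E_x$ spanning a parallelepiped of maximal volume. By Cramer's rule, every $v\in E_x$ is a linear combination of the $v_i$ with coefficients in $[-1,1]$. Set $y_i=\exp_x(3v_i/4)$ for $1\leq i\leq n$.

Fix $g$ and let $\rho=\max_i\delta_g(y_i)$. For $z\in\M$ define
$$\xi(z)=Z(z)-Z(g^{-1}z),\qquad W(z)=f(|xz|)+f(|x,g^{-1}z|).$$
Let $v\in E_x$ be non-zero, and write $b=|v|$, $u=v/b$ and $\gamma(t)=\exp_x(tu)$. For $0<t\leq b$ consider the functions
$$S(z)=\cosh|z\gamma(-t)|+\cosh|z\tilde\gamma(t)|,\qquad S'(z)=\cosh|z\gamma(t)|+\cosh|z\tilde\gamma(-t)|.$$
Their minimum values are $2\cosh(A/2)$ and $2\cosh(A'/2)$, where $A$ and $A'$ belong to the interval $I=[-t,t]$. Applying Lemma \ref{lem:opposing} to $z$ and to $g^{-1}z$, we get
\begin{equation}\label{eq:trap}
(\cosh t-2\coth b\sinh t)\,W(z)\leq S(z)-2\cosh t-\sinh t\,\langle u,\xi(z)\rangle\leq\cosh t\,W(z).
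\end{equation}
The same holds for $S'$ with $-u$ in place of $u$. Note that $\xi$ and $W$ do not depend on $v$.

We first use the upper bound in \eqref{eq:trap}, with $v=v_i$ and $t=b/2$. By convexity, $2\cosh(A/2)-2\cosh t\geq(A-2t)\sinh t$, and likewise for $A'$. Hence for all $z,z'\in\M$,
$$A-2t\leq W(z)\coth t+\langle u,\xi(z)\rangle,\qquad A'-2t\leq W(z')\coth t-\langle u,\xi(z')\rangle.$$
The left sides add up to $e(I)$. Lemma \ref{lem:four}(ii) with $h=b/4$ gives $e(I)\geq-2f(\rho)\coth(b/4)$. We multiply by $b$ and use $s\coth s\leq1.01$ for $0<s\leq R$ to obtain
$$\langle v_i,\xi(z')-\xi(z)\rangle\leq3\big(W(z)+W(z')\big)+9f(\rho).$$
We may exchange $z$ and $z'$, and the left side is linear in $v_i$. It follows that for every $v\in E_x$,
\begin{equation}\label{eq:linear}
|\langle v,\xi(z)-\xi(z')\rangle|\leq3n\big(W(z)+W(z')\big)+9nf(\rho).
\end{equation}

We now use the lower bound in \eqref{eq:trap}, with any non-zero $v\in E_x$ and $t=b/(6n)$. Let $z$ minimize $S$ and let $z'$ minimize $S'$. We have $(\sinh t)/b\leq1.01/(6n)$ and $2\coth b\sinh t\leq0.18$. Adding the two lower bounds and applying \eqref{eq:linear} gives
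\begin{align*}
2\cosh(A/2)+2\cosh(A'/2)-4\cosh t&\geq(1-0.18-0.505)\big(W(z)+W(z')\big)-1.6f(\rho)\\
&\geq-1.6f(\rho).
\end{align*}
Next,
$$\cosh A-\cosh2t=2\big(\cosh^2(A/2)-\cosh^2t\big)\geq4\cosh t\,\big(\cosh(A/2)-\cosh t\big),$$
and likewise for $A'$. Therefore $\cosh A+\cosh A'-2\cosh2t\geq-3.2f(\rho)\cosh t$. Finally apply Lemma \ref{lem:four}(i) to $I$ with $\tau=0$, where $\alpha=\beta=1/(2\cosh t)$. It gives
$$F(t)\leq4F(0)\cosh^2t+3.2f(\rho)\cosh t\leq9f(\rho),$$
and so $\delta_g(\gamma(t))\leq3\rho$.
\end{proof}

Combining this with Proposition \ref{prop:generic}, we can control the displacement over a whole ball.

\begin{thm}\label{thm:frame}
There are points $y_0,\dots,y_n\in B(p,2R)$ such that
$$\delta_g(w)\leq(90n)^3\max_i\delta_g(y_i)$$
for every isometry $g$ of $\M$ and every $w\in B(p,3R)$.
\end{thm}

\begin{proof}
Take $x$ from Proposition \ref{prop:generic} and the corresponding $y_i$ from Proposition \ref{prop:stable}. They lie in $B(p,2R)$. Let $\rho=\max_i\delta_g(y_i)$.

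Let $q\in\Omega_x$ with $q\neq x$. There is a segment of length $L\leq2R$ which starts at $q$ and passes through $x$ at time $\ell=(1-\eta)L$. Its two tangent vectors at $x$ of length $\eta L$ belong to $E_x$. So $\delta_g\leq3\rho$ at the two points of the segment at distance $h=\eta L/(6n)$ from $x$. Lemma \ref{lem:extrapolate} gives
$$\delta_g(q)\leq\frac{36n}\eta\rho=3600n^2\rho.$$
This bound also holds for $q=x$.

For $w\in B(p,3R)$ take the segment given by Proposition \ref{prop:generic}, and let $L$ now be its length. Lemma \ref{lem:extrapolate} with $\ell=(1-2\eta)L$ and $h=\eta L$ gives $\delta_g(w)\leq(2/\eta)\,3600n^2\rho\leq(90n)^3\rho$.
\end{proof}

\section{Nilpotency theorem}

We will build a nilpotent subgroup by adding one central element at a time, and each addition will increase the index by a bounded factor. We therefore need a good bound on the number of steps. Gromov's angle argument gives a bound which is exponential in the dimension. Lemma \ref{lem:contract} does better, since it lets us double a separated set at each step.

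\begin{lem}\label{lem:chain}
Let $Y$ be a manifold of dimension $k$, let $y\in Y$, and let $r\geq3$. Let $\{1\}=H_0\subset H_1\subset\dots\subset H_r$ be a strictly increasing chain of discrete groups of isometries of $Y$. Let $\rho_j$ be the minimum of $|y,gy|$ over $g\in H_j\setminus H_{j-1}$, and suppose that $0<\rho_1\leq\dots\leq\rho_r\leq r^{-2}$. Then $2^r\leq(30r^2)^k$.
\end{lem}

\begin{proof}
Let $g_j\in H_j\setminus H_{j-1}$ attain $\rho_j$. Put $\rho_{r+1}=\rho_r$, $\theta=\theta(1/r)$ and $\kappa=\theta\cdot(1-1/r)$. By downward induction on $j$ we construct a set $P_j$ of $2^{r-j}$ points in $B(y,(r-j)\rho_{j+1})$ whose $H_j$-orbits are at mutual distances at least $\kappa^{r-j}\rho_{j+1}/r$. We start with $P_r=\{y\}$.

Suppose that $j\geq1$ and we have $P_j$. Replace each $q\in P_j$ by a point of its $H_j$-orbit nearest to $y$, and choose a segment from $y$ to $q$. This segment and all its $H_j$-translates are segments from the closed set $H_jy$, and they have length at most $1/r$. Let $m_q$ be the point a fraction $\lambda=(1-1/r)\rho_j/\rho_{j+1}$ of the way along it, and set
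$$P_{j-1}=\{m_q,\ g_jm_q:\ q\in P_j\}.$$
These points lie within $(r-j)\rho_j+\rho_j$ of $y$. For $q\neq q'$ and $g\in H_j$, Lemma \ref{lem:contract} gives
$$|m_q,gm_{q'}|\geq\theta\lambda\,|q,gq'|\geq\kappa^{r-j+1}\rho_j/r.$$
For $g\in H_{j-1}g_j$ the same lemma gives
$$|m_q,gm_q|\geq\theta(1-\lambda)\,|y,gy|\geq\theta\rho_j/r\geq\kappa^{r-j+1}\rho_j/r.$$
So $P_{j-1}$ has twice as many points as $P_j$, and their $H_{j-1}$-orbits are separated as required.

Since $r\geq3$ we have $\kappa^r\geq\frac{17}{18}\cdot\frac8{27}>\frac15$. Thus $P_0$ consists of $2^r$ points in a ball of radius $r\rho_1\leq1/3$, with mutual distances at least $\rho_1/(5r)$. Apply Lemma \ref{lem:pack} with $T=5r^2$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\M$ be a complete $n$-manifold with sectional curvature at least $-1$. Let $\Gamma$ be a discrete group of isometries of $\M$ generated by elements which move a point $p$ by at most $1/C(n)$. Then $\Gamma$ has a nilpotent subgroup of index at most $C(n)$.
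\end{thm}

\begin{proof}
We begin with the constants. Set
$$k=n(n+1),\qquad r=\lceil8k\log_2k\rceil,\qquad\Lambda=n(90n)^3,\qquad Q=(46n)^{4k}.$$
Since $k\geq6$ we have $r\leq8.1k\log_2k\leq16n^3$, and
$$\log_2(30r^2)\leq11+2\log_2k+2\log_2\log_2k<8\log_2k.$$
Also $r+1\leq46n^2\log n$ and $\log(2Q)\leq40n^2\log n$. It follows that
\begin{equation}\label{eq:const}
2^r>(30r^2)^k,\qquad(2Q)^{r+1}\leq C(n).
\end{equation}
Recalling that $R=(10n)^{-7}$, we have in addition
\begin{equation}\label{eq:const2}
5nR\leq r^{-2},\qquad5nR\Lambda\leq2/5,\qquad(6\Lambda)^k\leq Q,\qquad1/Q\leq R.
\end{equation}

Let $Y=\M^{n+1}$ with the product metric. It has dimension $k$ and sectional curvature at least $-1$, and $\Gamma$ acts on it diagonally. Let $y=(y_0,\dots,y_n)$ be given by Theorem \ref{thm:frame}, and define $\|g\|=|y,gy|$. If $\|g\|=0$ then $g$ fixes $B(p,3R)$ pointwise, so $g=1$. As $\Gamma$ is discrete, only finitely many of its elements have norm below any given bound.

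Suppose that $h$ moves $p$ by at most $R$. Then $hy_i\in B(p,3R)$ for each $i$, and $\delta_{h^{-1}gh}(y_i)=\delta_g(hy_i)$. Theorem \ref{thm:frame} and the inequality $\sqrt{n+1}\leq n$ give
\begin{equation}\label{eq:conj}
\|h\|\leq5nR,\qquad\|h^{-1}gh\|\leq\Lambda\|g\|\quad\text{for all }g\in\Gamma.
\end{equation}

Put $\epsilon_j=(2Q)^j/C(n)$. By \eqref{eq:const} and \eqref{eq:const2}, $Q\epsilon_{j-1}\leq R$ for $1\leq j\leq r$. Starting from $\Gamma_0=\Gamma$ and $H_0=\{1\}$, we construct subgroups $H_j\subseteq\Gamma_j$ such that $H_j$ is normal in $\Gamma_j$, and $\Gamma_j$ is generated by its elements which move $p$ by at most $\epsilon_j$. We stop as soon as $H_j=\Gamma_j$.

Suppose that $1\leq j\leq r$ and $H_{j-1}\neq\Gamma_{j-1}$. Choose $g_j\in\Gamma_{j-1}\setminus H_{j-1}$ of least norm, and call this norm $\rho_j$. Some generator of $\Gamma_{j-1}$ lies outside $H_{j-1}$, so $\rho_j\leq5nR$ by \eqref{eq:conj}. Elements of $\Gamma_{j-1}$ in different cosets of $H_{j-1}$ send $y$ to points at least $\rho_j$ apart. By Lemma \ref{lem:pack} and \eqref{eq:const2}, at most $Q$ cosets contain an element of norm at most $\Lambda\rho_j$.

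Let $O_i$ be the set of cosets $h^{-1}g_jhH_{j-1}$, where $h$ is a word of length at most $i$ in the generators of $\Gamma_{j-1}$. A word of length at most $Q$ moves $p$ by at most $Q\epsilon_{j-1}\leq R$. So \eqref{eq:conj} shows that $O_Q$ has at most $Q$ elements. The sets $O_0\subseteq O_1\subseteq\dots\subseteq O_Q$ are non-empty, and hence $O_i=O_{i+1}$ for some $i<Q$. This $O_i$ is invariant under conjugation by every generator. It is therefore the whole conjugacy class of $g_jH_{j-1}$ in $\Gamma_{j-1}/H_{j-1}$.

Define $\Gamma_j$ to be the preimage in $\Gamma_{j-1}$ of the centralizer of $g_jH_{j-1}$, and let $H_j=\langle H_{j-1},g_j\rangle$. Then $\Gamma_j$ has index at most $Q$ in $\Gamma_{j-1}$, with coset representatives of length less than $Q$. By Schreier's lemma it is generated by words of length less than $2Q$, and these move $p$ by at most $\epsilon_j$. Moreover $H_j/H_{j-1}$ is central in $\Gamma_j/H_{j-1}$, so $H_j$ is normal in $\Gamma_j$. This completes the step.

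Suppose that we could carry out $r$ steps. Both $H_j\setminus H_{j-1}$ and $\Gamma_j\setminus H_j$ are contained in $\Gamma_{j-1}\setminus H_{j-1}$. So $\rho_j$ is the least norm in $H_j\setminus H_{j-1}$, and
$$0<\rho_1\leq\dots\leq\rho_r\leq5nR\leq r^{-2}.$$
Lemma \ref{lem:chain} then contradicts \eqref{eq:const}.

Thus $\Gamma_j=H_j$ for some $j<r$. For $1\leq i\leq j$ we have $\Gamma_j\subseteq\Gamma_i$, and so $[\Gamma_j,H_i]\subseteq H_{i-1}$. Hence $H_0\subset\dots\subset H_j$ is a central series of $\Gamma_j$. This group is nilpotent, and its index in $\Gamma$ is at most $Q^j\leq C(n)$.
\end{proof}

\section{Applications to fundamental groups}

We now return to loops. The fundamental group acts as a discrete group of isometries on the universal cover, and a loop of length $\epsilon$ at $p$ moves a lift of $p$ by at most $\epsilon$.

\begin{cor}
Let $\M$ be a complete $n$-manifold with sectional curvature at least $-1$. The subgroup of $\pi_1(\M,p)$ generated by the loops of length at most $1/C(n)$ has a nilpotent subgroup of index at most $C(n)$. If the diameter of $\M$ is at most $1/(2C(n))$, then the same is true of $\pi_1(\M)$.
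\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the universal cover. For the second statement, recall that $\pi_1(\M,p)$ is generated by loops of length at most twice the diameter.
\end{proof}

\begin{cor}\label{cor:nonneg}
Let $\M$ be a complete $n$-manifold with non-negative sectional curvature. Then $\pi_1(\M)$, and every finitely generated discrete group of isometries of $\M$, has a nilpotent subgroup of index at most $C(n)$.
\end{cor}

\begin{proof}
Scale the metric down until the members of a finite generating set move $p$ by at most $1/C(n)$. The curvature stays non-negative, so Theorem \ref{thm:main} applies. The group $\pi_1(\M)$ is finitely generated \cite{Gromov}, and we let it act on the universal cover.
\end{proof}

It is natural to ask how far $C(n)$ is from the best possible index. The symmetric group on $n+2$ letters acts effectively on the round $n$-sphere, and its nilpotent subgroups have order at most $2^{n+1}$ \cite{Dixon}. So the index in Theorem \ref{thm:main} and Corollary \ref{cor:nonneg} cannot be less than $(n+2)!/2^{n+1}$. The logarithm of the optimal index therefore lies between a constant multiple of $n\log n$ and $2000\,n^4\log^2n$. We do not expect the exponent $4$ to be sharp. Our proof takes $O(n^2\log n)$ steps, and at each one it pays for a packing in a space of dimension $n(n+1)$.

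In two respects the ineffective results say more than ours. The nilpotent subgroup in \cite{KW} has a central series with at most $n$ cyclic factors, whereas our construction allows $O(n^2\log n)$ of them. Also, \cite{KW} needs only a lower bound on the Ricci curvature, while we use Toponogov's theorem throughout. One direction for future work is a version of Theorem \ref{thm:frame} under a Ricci bound. We also leave open the conjecture of Fukaya and Yamaguchi that, for fundamental groups of non-negatively curved manifolds, some subgroup of bounded index is abelian. See \cite{Wiemeler} for recent progress on this in the presence of torus symmetry.

\section{Index of Notation}

\begin{itemize}
\item[$\M$] is a complete Riemannian $n$-manifold with sectional curvature at least $-1$.
\item[$C(n)$] is $\exp(2000\,n^4\log^2n)$.
\item[$R,\eta$] are the constants $(10n)^{-7}$ and $1/(100n)$.
\item[$f,\theta$] are the functions $\cosh t-1$ and $D/\sinh D$.
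\item[$c_{w,\lambda}$] is the contraction towards $w$ with ratio $\lambda$.
\item[$E_x$] is the cone of extendable directions at $x$.
\item[$\Omega_x$] is the set of ends of those segments between points of $B(p,R)$ which pass through $x$ a fraction $\eta$ of the way along.
\item[$\delta_g$] is the displacement function of the isometry $g$.
\item[$e(I)$] is the excess of a segment and its image over the interval $I$.
\item[$Z(z)$] is a vector at $x$ of length $\sinh|xz|$, tangent to a segment to $z$.
\item[$y_i$] are the $n+1$ points which control displacement.
\item[$\|g\|$] is the displacement of $(y_0,\dots,y_n)$ in $\M^{n+1}$.
\item[$\Gamma_j,H_j$] are the successive centralizers and the terms of the central series.
\item[$Q,r$] bound the index at each step and the number of steps.
\end{itemize}

\end{document}
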